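\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bF}{\mathbf F}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\numberwithin{equation}{section}

\title{Baker's theorem over the field of values of Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We show in this paper that Baker's theorem on linear forms in logarithms remains true when the algebraic coefficients are replaced by values of Mahler functions.

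Let $\Q\subset\C$ be the field of algebraic numbers. An \emph{$M$-function} is a series $f\in\Q[[z]]$ satisfying an equation
$$
a_0(z)f(z)+a_1(z)f(z^q)+\cdots+a_k(z)f(z^{q^k})=0\,,
$$
where $q\geq2$ is an integer, $a_i\in\Q[z]$ and $a_0\neq0$. Such a series has its coefficients in a number field, converges near the origin, and extends meromorphically to the open unit disk (see \cite{AF_Liouville}). An \emph{$M$-value} is a number $f(\alpha)$, where $\alpha\in\Q$, $0<|\alpha|<1$, is not a pole of $f$. A real number has \emph{linear complexity} in an integer base $b\geq 2$ if the number $p(n)$ of distinct blocks of $n$ digits in its expansion is $O(n)$.

We let $\bR$ be the $\Q$-algebra generated by all $M$-values and all real numbers of linear complexity, and $\bF$ be its field of fractions. The parameters $q$, $\alpha$ and $b$ may change from one generator to another.

\begin{thm}\label{thm:main}
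Let $\lambda_1,\ldots,\lambda_r$ be complex numbers, linearly independent over $\mathbb Q$, such that $e^{\lambda_1},\ldots,e^{\lambda_r}$ are algebraic. Then $1,\lambda_1,\ldots,\lambda_r$ are linearly independent over $\bF$.
\end{thm}

With $\Q$ in place of $\bF$, this is Baker's theorem \cite[Theorem~2.1]{Baker}, which our proof does not use. Much is now known about the relations among $M$-values themselves. Adamczewski and Faverjon \cite{AF_Annals,AF_add,AF_disjoint} proved that values attached to pairwise multiplicatively independent integers $q$, or to pairwise multiplicatively independent points, behave independently. Far less is known about their relation to the classical constants. No classical transcendental constant is known to be an $M$-value \cite{Ad13}, yet we know of no earlier proof that $\pi$ or $\log 2$ is not one. Even the case of automatic numbers, which are very particular $M$-values \cite{Co68}, is singled out as a major problem in \cite{AF18}. Theorem~\ref{thm:main} answers this question, and it also extends the Hermite--Lindemann and Gelfond--Schneider theorems.

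\begin{coro}\label{coro}
Let $\mathcal L$ be the $\Q$-vector space spanned by $1$ and the logarithms of algebraic numbers.
\begin{itemize}
\item[\rm(i)] A quotient of two elements of $\mathcal L$ belongs to $\bF$ only if it is algebraic. In particular, none of $\pi$, $\log 2$ and $\log3/\log2$ is an $M$-value, or a rational expression in $M$-values.
\item[\rm(ii)] If $\xi\in\bF$ is nonzero, then $e^\xi$ is transcendental.
\item[\rm(iii)] If $\xi\in\bF\setminus\mathbb Q$ and $\lambda$ is a nonzero logarithm of an algebraic number, then $e^{\xi\lambda}$ is transcendental.
\end{itemize}
\end{coro}

For (i), write both elements in terms of the same $1,\lambda_1,\ldots,\lambda_r$ and compare coefficients. Parts (ii) and (iii) are the cases $r=1$ and $r=2$ of Theorem~\ref{thm:main}. As an example, take $\xi=\sum_{n\geq0}(2/3)^{2^n}$, or the Thue--Morse number, or a Sturmian number. Then $e^\xi$, $2^\xi$, $e^{\pi\xi}$ and $\xi\pi+\log2$ are transcendental.

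The proof also provides a lower bound, with an ineffective constant.

\begin{thm}\label{thm:measure}
Let $\lambda_1,\ldots,\lambda_r$ be as in Theorem~\ref{thm:main} and let $\xi_1,\ldots,\xi_d\in\bR$. There exists $C>0$ with the following property. Let $H\geq2$, and let $\beta_0,\ldots,\beta_r$ be linear combinations of $\xi_1,\ldots,\xi_d$ with integer coefficients of absolute value at most $H$. If $\max_i|\beta_i|\geq1/H$, then
$$
|\beta_0+\beta_1\lambda_1+\cdots+\beta_r\lambda_r|\geq H^{-C}\,.
$$
\end{thm}

Thus $\pi+\xi$ is never a Liouville number when $\xi$ is a real $M$-value. That $M$-values themselves are not Liouville numbers was proved in \cite{AF_Liouville}. We stress that our results are linear. They do not show that $\pi$ is transcendental over $\bF$, and we cannot prove that $\pi^2\notin\bF$.

\medskip

The proof has two parts. The first is a Diophantine inequality (Proposition~\ref{prop:ineq}), obtained by the method with which OpenAI \cite{OpenAI} proved that $\pi$ has irrationality exponent $2$. We take from that paper the interpolation with separated weights, the plan of its proof, and the use of truncated logarithms in an interpolation determinant. These in turn build on ideas of Roth, Philippon \cite{Ph86} and Laurent \cite{La91}. The method has since been extended to logarithms of rational numbers \cite{LJZ}, to linear forms in several logarithms \cite{Ch,ChCh}, and to $p$-adic approximation problems for $\pi$ \cite{baseb,Ridoutpi}. We need a version with many small linear forms and several places of an arbitrary number field, so we prove it in full.

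The second part turns one relation with coefficients in $\bR$ into many small linear forms, by multiplying it by monomials. This device is related to the work of Corvaja and Zannier \cite{CZ02,CZ05} on the Subspace Theorem and Mahler's method. The key observation is that each coordinate has a bounded cost, whereas the average gain per form is unbounded, because the number of monomials grows subexponentially. This is what allows arbitrary algebraic points and arbitrary logarithms.

\section{Auxiliary results}

\subsection{An interpolation lemma}

Let $N,m,R,w_1,\ldots,w_m$ be positive integers, and let $\theta,\eta\in(0,1)$ be rational. Set
$$
d:=N+m\,,\qquad w_0:=mR\,,\qquad C_0:=d!^2(d/\eta)^d\theta^{-m}\,.
$$
For $l\in\N^N$ and $\mu\in\N^m$, set $|l|:=\sum_a l_a$ and $|\mu|_w:=\sum_i w_i\mu_i$. We use variables $W_a,t_a$, $1\leq a\leq N$, and $X_i,u_i$, $1\leq i\leq m$. The \emph{weight} of $W^lX^\mu$ is $w_0|l|+|\mu|_w$, and the weight of a polynomial is the largest weight of its monomials. The \emph{order} of $t^su^\nu$ is $m|s|+|\nu|_w/\theta$, and the order of a power series is the smallest order of its monomials.

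Fix vectors $x_i=(x_{i,a})_a\in\C^N$, $1\leq i\leq m$. We expand a polynomial in $W,X$ at a point $(\gamma,\gamma')$ of $G:=(\C^*)^N\times\C^m$ by substituting
$$
W_a=\gamma_ae^{t_a}\,,\qquad X_i=\gamma'_i+\sum_ax_{i,a}t_a+u_i\,.
$$
Its \emph{$H$-jet} at this point consists of the terms of order less than $H$.

\begin{lem}\label{lem:interp}
Let $\Sigma\subset G$ be a finite set. Assume the following.
\begin{itemize}
\item[\rm(a)] $(1+\eta)\theta<1$, $R>N^2d/\eta$, and $\#\Sigma\cdot R^N\theta^m(1+2\eta)^d<1$.
\item[\rm(b)] $w_i>C_0w_0^Nw_1\cdots w_{i-1}$ for $1\leq i\leq m$.
\item[\rm(c)] For every $i$, the map $(W,X_i)$ is injective on $\Sigma$, and the coordinates of $x_i$ satisfy no nontrivial linear relation with integer coefficients of absolute value at most $C_0$.
\end{itemize}
Then, for infinitely many integers $H$, arbitrary $H$-jets at the points of $\Sigma$ are attained simultaneously by a polynomial of weight at most $H$.
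\end{lem}

\begin{proof}
We follow the plan of \cite[Section~2]{OpenAI}; the main changes are in Step~3. For an irreducible curve $\mathcal C\subset G$, set
\begin{align*}
\deg\mathcal C&:=\sum_P\max_{a,i}\Big\{0,-\frac{\ord_PW_a}{w_0},-\frac{\ord_PX_i}{w_i}\Big\}\,,\\
\mult\mathcal C&:=\sum_{P\mapsto\Sigma}\min_{a,i}\Big\{\frac{\ord_Pt_a}{m},\frac{\theta\ord_Pu_i}{w_i}\Big\}\,.
\end{align*}
Here $P$ runs over the points of the smooth projective model of $\mathcal C$, and only over those above $\Sigma$ in the second sum. We first prove that
\begin{equation}\label{eq:curve}
\deg\mathcal C\geq(1+\eta)\mult\mathcal C\,.
\end{equation}
Assume that $\mathcal C$ violates \eqref{eq:curve}.

\step{Step 1: a subvariety containing $\mathcal C$.}
As $H\to\infty$, the numbers of monomials of weight at most $H$ and of order less than $H$ are asymptotic to
$$
\frac{H^d}{d!\,w_0^Nw_1\cdots w_m}\qquad\text{and}\qquad\frac{\theta^mH^d}{d!\,m^Nw_1\cdots w_m}\,,
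$$
respectively. By (a), for large $H$ there is a polynomial $F\neq0$ of weight at most $H$ and of order at least $(1+2\eta)H$ at every point of $\Sigma$. The commuting derivations
$$
D_a:=W_a\frac{\partial}{\partial W_a}+\sum_ix_{i,a}\frac{\partial}{\partial X_i}\,,\qquad\partial_i:=\frac{\partial}{\partial X_i}
$$
do not increase the weight, and act on expansions as $\partial/\partial t_a$ and $\partial/\partial u_i$. Give them the \emph{costs} $m$ and $w_i/\theta$, and add costs under composition. A derivative of $F$ of cost at most $\eta H$ has order at least $(1+\eta)H$ on $\Sigma$. On $\mathcal C$, it has at least $(1+\eta)H\mult\mathcal C$ zeros and at most $H\deg\mathcal C$ poles, so it vanishes identically.

Set $\varepsilon:=\eta H/d$. For $0\leq j\leq d$, let $J_j$ be the ideal generated by the derivatives of $F$ of cost at most $j\varepsilon$, and let $V_j\subset G$ be its zero set. The largest dimension of a component of $V_j$ containing $\mathcal C$ lies between $1$ and $d-1$ and does not increase with $j$. Hence, for some $j<d$, the sets $V_j$ and $V_{j+1}$ have a common irreducible component $Z\supset\mathcal C$. Let $k\geq1$ be its codimension, and $\mathcal V$ its normal space at the generic point.

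\step{Step 2: a multiplicity estimate.}
Let $A\subset\{\partial/\partial W_a,\partial_i\}$ and $B\subset\{D_a,\partial_i\}$ be two sets of $k$ vector fields, each giving a basis of $\mathcal V$. Attach the number $w_i$ to $\partial_i$ and the number $w_0$ to the other fields, and let $w(A)$ and $w(B)$ be the corresponding products. Let $c(B)$ be the product of the costs of the elements of $B$. The coordinates not indexed by $A$ are algebraically independent on $Z$. They generate a subfield $E$ of $\C(Z)$ of finite index $\delta_A$. We claim that
\begin{equation}\label{eq:mult}
\delta_A\,w(A)\leq k!^2(d/\eta)^kc(B)\leq C_0\,w(B)\,.
\end{equation}

Let $(\mathcal O,\mathfrak p)$ be the local ring of $G$ along $Z$, and $L$ the length of $\mathcal O/J_j\mathcal O$. View the generators of $J_j$ as polynomials over $E$ in the $k$ variables indexed by $A$. Then $Z$ is an isolated closed point, of degree $\delta_A$, of the zero set of $k$ generic linear combinations of them. B\'ezout's theorem in $(\mathbb P^1_E)^k$ gives $\delta_AL\leq k!H^k/w(A)$.

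Write $B=\{\nabla_1,\ldots,\nabla_k\}$, and choose $g_1,\ldots,g_k\in\mathfrak p$ such that the matrix $(\nabla_bg_{b'})$ is the identity modulo $\mathfrak p$. List the multi-indices $\kappa$ for which $\nabla^\kappa$ has cost at most $\varepsilon$ as $\kappa_1,\kappa_2,\ldots$, by nondecreasing sum of coordinates. There are at least $\varepsilon^k/(k!\,c(B))$ of them. By Leibniz's rule, the sets
$$
\{f\in\mathcal O:\nabla^{\kappa_1}f,\ldots,\nabla^{\kappa_h}f\in\mathfrak p\}
$$
are ideals, and they contain $J_j$ because $Z\subset V_{j+1}$. They decrease strictly with $h$, as the elements $g^{\kappa_h}$ show. Hence $L\geq\varepsilon^k/(k!\,c(B))$, and \eqref{eq:mult} follows.

\step{Step 3: the shape of $Z$.}
Choose $B$ by running through $D_1,\ldots,D_N,\partial_1,\ldots,\partial_m$ in this order, keeping each field whose image in $\mathcal V$ is independent of those already kept. Set $I:=\{i:\partial_i\in B\}$.

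Let $i\notin I$, and suppose that the image of $\partial_i$ in $\mathcal V$ is nonzero. This image is a combination of earlier elements of $B$, so it is independent of the $\partial_{i'}$ with $i'\in I$, $i'>i$. Extend $\partial_i$ and these $\partial_{i'}$ to a basis $A$. The last of $\partial_1,\ldots,\partial_m$ that belongs to exactly one of $A$ and $B$ then belongs to $A$. By (b), we get $w(A)>C_0w(B)$, contrary to \eqref{eq:mult}.

Thus $\partial_i$ is tangent to $Z$ for all $i\notin I$, so that $Z=Z'\times\C^{m-\#I}$, with $Z'\subset(\C^*)^N\times\C^I$. Moreover, $\mathcal V$ is the direct sum of the span of the $D_a$ and of the lines spanned by the $\partial_i$, $i\in I$. In the frame $(D_a,\partial_i)$, a tangent vector to $Z$ therefore has no component along $\partial_i$ for $i\in I$. This means that
\begin{equation}\label{eq:diff}
dX_i=\sum_ax_{i,a}\frac{dW_a}{W_a}\quad\text{on }Z'\,,\qquad i\in I\,.
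\end{equation}
If $I$ were empty, we would have $k\leq N$, $w(A)=w_0^k$ and $c(B)=m^k$. Then \eqref{eq:mult} would give $R\leq N^2d/\eta$, contrary to (a). So we can fix some $i\in I$.

We now show that $Z'$ is a point. By \eqref{eq:diff}, the field $\C(Z')$ is algebraic over its subfield generated by the $W_a$. Let $(W_a)_{a\in J}$ be any transcendence basis taken among them. The fields $\partial/\partial W_a$, $a\notin J$, and $\partial_{i'}$, $i'\in I$, form a basis $A$ with $w(A)=w(B)$. Hence
\begin{equation}\label{eq:degree}
[\C(Z'):\C(W_a:a\in J)]=\delta_A\leq C_0\,.
\end{equation}
Suppose that $J$ contains an index $b$. View $\C(Z')$ as a function field in one variable over the relative algebraic closure of $\C(W_a:a\in J\setminus\{b\})$. By \eqref{eq:degree}, applied to the bases obtained by exchanging $b$, every $W_a$ is either constant or of degree at most $C_0$. Taking residues in \eqref{eq:diff} at a zero $P$ of $W_b$ gives $\sum_ax_{i,a}\ord_PW_a=0$. This contradicts (c).

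Therefore $W$ and $X_i$ are constant on $\mathcal C$, and by (c) the curve meets $\Sigma$ at a single point $(\gamma,\gamma')$. Let $X_{i'}$ be nonconstant on $\mathcal C$. On the branches through this point we have $t=0$ and $u_{i'}=X_{i'}-\gamma'_{i'}$. The latter function has at most $w_{i'}\deg\mathcal C$ zeros. Thus $\mult\mathcal C\leq\theta\deg\mathcal C$. Since $(1+\eta)\theta<1$, this contradiction proves \eqref{eq:curve}.

\step{Step 4: from curves to jets.}
Choose an integer $H_0>0$ such that $H_0/w_0$ and all $H_0/w_i$ and $\theta H_0/w_i$ are integers. Embed $\C^d$ in a projective space by the monomials of weight at most $H_0$. Let $\overline G$ be the closure of the image and $\mathcal H$ its hyperplane class. Let $\mathcal I$ be the ideal sheaf, cosupported on $\Sigma$, which is generated in each completed local ring by the $t_a^{H_0/m}$ and the $u_i^{\theta H_0/w_i}$. Blow up $\mathcal I$, and let $\mathcal E$ be the exceptional divisor.

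On the strict transform of a curve $\mathcal C\subset G$, the classes $\mathcal H$ and $\mathcal E$ have degrees $H_0\deg\mathcal C$ and $H_0\mult\mathcal C$. Curves at the boundary of $G$ do not meet $\mathcal E$, and $-\mathcal E$ is positive on contracted curves. By \eqref{eq:curve}, the class $\mathcal H-(1+\eta)\mathcal E$ is therefore nef. For large $q$, the class $q\mathcal H-\mathcal E$ is ample. Since $\mathcal H-\mathcal E$ is a positive combination of these two classes, it is ample \cite[Corollary~1.4.10]{Laz}.

For large $n$, the cohomology of $\mathcal I^n(n\mathcal H)$ on $\overline G$ equals that of $n(\mathcal H-\mathcal E)$ on the blow-up \cite[Lemma~5.4.24]{Laz}. So its $H^1$ is zero by Serre's vanishing theorem, and the sections of $n\mathcal H$ take all possible values modulo $\mathcal I^n$. For large $n$, these sections are polynomials of weight at most $nH_0$. The elements of $\mathcal I^n$ have order at least $nH_0$. We conclude by taking $H=nH_0$.
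\end{proof}

\subsection{A Diophantine inequality}\label{sec:ineq}

Let $K\subset\C$ be a number field and $v_0$ the place given by this inclusion. For each place $v$, the absolute value $|\cdot|_v$ extends a standard one on $\mathbb Q$, and $n_v$ is the local degree. Let $S$ be a finite set of places containing the archimedean ones, and $\mathcal O_S$ the ring of $S$-integers.

Let $\alpha_1,\ldots,\alpha_n$, $n\geq0$, be multiplicatively independent $S$-units, with logarithms $\ell_1,\ldots,\ell_n$. Set $\ell_0:=1$, $\ell_{n+1}:=2\pi\sqrt{-1}$, and
$$
\Lambda(g):=g_0\ell_0+\cdots+g_{n+1}\ell_{n+1}\,,\qquad g\in\Z^{n+2}\,.
$$

\begin{prop}\label{prop:ineq}
Let $N\geq1$, $y_0$ and $c_{a,v}$ $(1\leq a\leq N$, $v\in S)$ be integers, and let $\mathcal G$ be a finite subset of $(\Z^{n+2})^N$. For $y\in\Z$, let $\rk(y)$ be the rank of $\mathcal G$ after projection on the coordinates $g_{a,k}$ with $c_{a,v_0}<y$ and $0\leq k\leq n$. Assume that for every $T$ there exist an integer $w\geq T$ and $x\in\mathcal O_S^N$ such that:
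\begin{itemize}
\item[\rm(i)] $|x_a|_v\leq e^{-c_{a,v}w}$ for all $a$ and all $v\in S$;
\item[\rm(ii)] $|\sum_ax_a\Lambda(g_a)|\leq e^{-y_0w}$ for all $g\in\mathcal G$;
\item[\rm(iii)] the $x_a$ satisfy no nontrivial linear relation with integer coefficients of absolute value at most $T$.
\end{itemize}
Then
$$
\sum_{y\leq y_0}\rk(y)\leq-(n+2)\sum_{a=1}^N\sum_{v\in S}n_vc_{a,v}\,.
$$
\end{prop}

\begin{proof}
Set $b_v:=\min_ac_{a,v}$ and $h:=-\sum_{v\in S}n_vb_v$. The product formula, applied to the nonzero $S$-integer $x_1$, shows that $h\geq0$. Fix a positive integer $Q$ exceeding $y_0-b_{v_0}$ and all $c_{a,v}-b_v$. For $v\in S$ and $1\leq y\leq Q$, set
$$
I_v(y):=\{a:c_{a,v}<b_v+y\}\,,\qquad\phi_v(y):=(n+2)(N-\#I_v(y))+r_v(y)\,,
$$
where $r_v(y):=\rk(b_v+y)$ if $v=v_0$ and $b_v+y\leq y_0$, and $r_v(y):=0$ otherwise. Note that $\phi_v(y)\leq(n+2)N$. As $\sum_y(N-\#I_v(y))=\sum_a(c_{a,v}-b_v)$, it is enough to prove that
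\begin{equation}\label{eq:goal}
\sum_{v\in S}n_v\sum_{y=1}^Q\phi_v(y)\leq(n+2)Nh\,.
\end{equation}

\step{Step 1: the determinant.}
Fix $\sigma\in(0,1)$, and choose rational numbers $\theta$ and $\eta$ with
$$
\sigma^2\leq-\log\theta-(n+2)N\sigma\leq2\sigma^2\,,\qquad1<1+2\eta<e^{\sigma^2/2}\,.
$$
Let $m$ be large and $R:=\lceil e^{\sigma m}\rceil$. Then Condition (a) of Lemma~\ref{lem:interp} holds for sets $\Sigma$ with $R^{(n+1)N}$ elements. Choose successively pairs $(w_i,x_i)$, $1\leq i\leq m$, that satisfy (b), as well as (i)--(iii) with $T\geq\max(C_0,R)$.

For $j=(j_{a,k})\in\{0,\ldots,R-1\}^{(n+1)N}$, where $1\leq a\leq N$ and $0\leq k\leq n$, consider the substitution
\begin{equation}\label{eq:subst}
W_a=e^{t_a}\prod_{k=1}^n\alpha_k^{j_{a,k}}\,,\qquad X_i=\psi_i+u_i\,,\qquad\psi_i:=\sum_ax_{i,a}(t_a-j_{a,0})\,.
\end{equation}
It is the expansion at a point of $G$. These points form a set $\Sigma$ satisfying (c), by (iii) and the multiplicative independence of the $\alpha_k$.

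Take a large $H$ given by Lemma~\ref{lem:interp}. Consider the matrix whose rows are indexed by the $(j,s,\nu)$ with $t^su^\nu$ of order less than $H$, whose columns are indexed by the monomials $W^lX^\mu$ of weight at most $H$, and whose entries are the Taylor coefficients
\begin{equation}\label{eq:entry}
\binom\mu\nu[t^s]\,W^l\psi^{\mu-\nu}\in K\,.
\end{equation}
Its rows are independent, and their number is
\begin{equation}\label{eq:M}
M\sim\frac{R^{(n+1)N}\theta^mH^d}{d!\,m^Nw_1\cdots w_m}\qquad(H\to\infty)\,.
\end{equation}
We choose $M$ columns giving a nonzero determinant $\Delta$.

From now on, the constants $C$ and those implied by $O$ may depend on the data of the proposition and on $\sigma,\theta,\eta$, but not on $m$, $w_i$, $x_i$ or $H$. The integer $H$ is taken large in terms of all other parameters. Since $w_i\geq w_0=mR$, we have
\begin{equation}\label{eq:errors}
|s|\leq H/m\,,\qquad R|l|\leq H/m\,,\qquad(CR)^{\mu_1+\cdots+\mu_m}\leq e^{O(H/m)}\,.
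\end{equation}

\step{Step 2: the places outside $S$.}
Let $L_i$ be the Taylor polynomial of $\log(1+\tau)$ of degree $T_i:=\lfloor w_i/(m\theta)\rfloor$. Set
$$
\tau_a:=e^{t_a}-1\,,\qquad u'_i:=u_i+\sum_ax_{i,a}(t_a-L_i(\tau_a))\,.
$$
Then $\tau^su'^\nu$ equals $t^su^\nu$ plus terms of larger order. Computing the jets in the variables $\tau,u'$ therefore does not change $\Delta$. In these variables,
$$
W_a=(1+\tau_a)\prod_k\alpha_k^{j_{a,k}}\,,\qquad X_i=\sum_ax_{i,a}(L_i(\tau_a)-j_{a,0})+u'_i\,.
$$
The column $(l,\mu)$ thus becomes $S$-integral after multiplication by the integer $\prod_i\operatorname{lcm}(1,\ldots,T_i)^{\mu_i}\leq3^{H/(m\theta)}$. Hence
\begin{equation}\label{eq:outside}
\sum_{v\notin S}n_v\log|\Delta|_v\leq O(MH/m)\,.
\end{equation}

\step{Step 3: reduction to a local estimate.}
By \eqref{eq:entry}, $\Delta$ is homogeneous in $x_i$ of degree $\delta_i$, where $\delta_i$ is the sum of the $\mu_i$ over the columns minus the sum of the $\nu_i$ over the rows. The pairs $(s,\nu)$ fill a simplex of dimension $d$, so the mean of $|\nu|_w$ over the rows is asymptotic to $\theta Hm/(d+1)$. It follows that
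\begin{equation}\label{eq:cost}
\sum_iw_i\delta_i\leq MH(1-\theta+O(1/m))\,.
\end{equation}
For $v\in S$, we work in a complete extension of $K_v$ whose absolute value takes every positive value, namely $\C$ when $v$ is archimedean. Multiply each $x_i$ by a scalar of absolute value $e^{b_vw_i}$, and let $\Delta_v$ be the resulting determinant. Then $\log|\Delta|_v=\log|\Delta_v|_v-b_v\sum_iw_i\delta_i$. Set
$$
\theta_v(y):=\theta\exp(\sigma\phi_v(y)-\sigma^2)<1\,,\qquad\Gamma_v:=\sum_{y=1}^Q(\theta_v(y)-\theta)\leq Q\,.
$$
We will prove that
\begin{equation}\label{eq:local}
\log|\Delta_v|_v\leq MH(-\Gamma_v+O(1/m))\,.
\end{equation}
Granting this, the product formula, \eqref{eq:outside} and \eqref{eq:cost} give
$$
\sum_{v\in S}n_v\Gamma_v\leq h(1-\theta)+O(1/m)\,.
$$
Let $m\to\infty$, divide by $\sigma$, and let $\sigma\to0$. We obtain \eqref{eq:goal}.

In the remaining steps, $v\in S$ is fixed and $x_i$ denotes the rescaled vector. We use the submultiplicative norm $\|\sum f_st^s\|:=\sum|f_s|_v\varrho^{|s|}$, where $\varrho:=1$ if $v$ is archimedean and $\varrho:=1/(2p)$ if $v$ divides the prime $p$. By \eqref{eq:errors}, we have $\|W^l\|\leq e^{O(H/m)}$, and extracting the coefficient of $t^s$ costs a factor at most $e^{O(H/m)}$. In particular, all entries of $\Delta_v$ are bounded by $e^{O(H/m)}$. We may thus assume that $\Gamma_v>0$.

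\step{Step 4: approximations to $\psi$.}
For each $j$ and $1\leq y\leq Q$, we construct affine functions $\psi_i^{(y)}$ of $t$ such that
\begin{equation}\label{eq:approx}
\|\psi_i-\psi_i^{(y)}\|\leq CRe^{-yw_i}\,.
\end{equation}
Write $I=I_v(y)$, and let $j_I$ be the part of $j$ indexed by $I$. We have $|x_{i,a}|_v\leq e^{-yw_i}$ for $a\notin I$. So, if $r_v(y)=0$, we can take
$$
\psi_i^{(y)}:=\sum_{a\in I}x_{i,a}(t_a-j_{a,0})\,.
$$

Suppose that $r_v(y)>0$, so that $v=v_0$. The projection of $\mathcal G$ generates a subgroup of rank $r_v(y)$ of $(\Z^{n+1})^I$. The box $\{0,\ldots,R-1\}^{(n+1)\#I}$ meets at most $CR^{(n+1)\#I-r_v(y)}$ of its cosets. Choose a representative $j^*$ in the box for each of them. Then $j_I-j^*$ is, for one such $j^*$, the projection of an integer combination $g$ of the elements of $\mathcal G$ with coefficients $O(R)$. View $j^*_a$ as an element of $\Z^{n+2}$ with last coordinate $0$, and set
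$$
\omega_a:=t_a-j_{a,0}+\Lambda(j_a^*)+\Lambda(g_a)\quad(a\in I)\,,\qquad\psi_i^{(y)}:=\sum_{a\in I}x_{i,a}(\omega_a-\Lambda(j^*_a))\,.
$$
Then $\|\omega_a\|\leq CR$ and, by \eqref{eq:subst}, $e^{\omega_a}=W_a$. Furthermore,
$$
\psi_i-\psi_i^{(y)}=\sum_{a\notin I}x_{i,a}(t_a-j_{a,0}+\Lambda(g_a))-\sum_{a=1}^Nx_{i,a}\Lambda(g_a)\,,
$$
so that \eqref{eq:approx} follows from (ii).

\step{Step 5: splitting the matrix.}
Set $\psi^{(0)}:=0$, $\psi^{(Q+1)}:=\psi$, and $\chi^{(y)}:=\psi^{(y+1)}-\psi^{(y)}$ for $0\leq y\leq Q$. Then $\|\chi_i^{(y)}\|\leq CRe^{-yw_i}$, and the entry \eqref{eq:entry} equals
$$
\sum_{\mu^{(0)}+\cdots+\mu^{(Q)}=\mu-\nu}\frac{\mu!}{\mu^{(0)}!\cdots\mu^{(Q)}!\,\nu!}\,[t^s]\,W^l\prod_{y=0}^Q(\chi^{(y)})^{\mu^{(y)}}\,.
$$
For a term of this sum, set $\kappa^{(y)}:=\nu+\mu^{(y)}+\cdots+\mu^{(Q)}$. Call the term \emph{good} if $|\kappa^{(y)}|_w>\theta_v(y)H$ for all $y\in\{1,\ldots,Q\}$. Since $|\nu|_w<\theta H$, a good term satisfies
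$$
\sum_{y=0}^Qy|\mu^{(y)}|_w=\sum_{y=1}^Q\big(|\kappa^{(y)}|_w-|\nu|_w\big)\geq\Gamma_vH\,.
$$
By \eqref{eq:errors}, the sum of the good terms is bounded by $e^{(-\Gamma_v+O(1/m))H}$.

The \emph{level} of any other term is the largest $y$ with $|\kappa^{(y)}|_w\leq\theta_v(y)H$. Whether a term has level $y$ depends only on $\nu,\mu^{(y)},\ldots,\mu^{(Q)}$. Summing first over $\mu^{(0)},\ldots,\mu^{(y-1)}$, we see that the terms of level $y$ add up to
\begin{equation}\label{eq:level}
\sum_{|\kappa|_w\leq\theta_v(y)H}\binom\mu\kappa[t^s]\,E_\kappa(t)\,W^l(\psi^{(y)})^{\mu-\kappa}\,.
\end{equation}
Here the polynomial $E_\kappa$ depends on the row but not on the column, and $\|E_\kappa\|\leq(CR)^{\kappa_1+\cdots+\kappa_m}$.

\step{Step 6: the matrices \eqref{eq:level} are close to matrices of small rank.}
Write $I=I_v(y)$ and $k=N-\#I$. Split $l$ as $(l_I,l')$, where $l'$ is indexed by the complement of $I$. Then $W^l(\psi^{(y)})^{\mu-\kappa}=W^{l'}\Phi$, where $\Phi:=W^{l_I}(\psi^{(y)})^{\mu-\kappa}$.

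If $r_v(y)=0$, then $\Phi$ is a series in $(t_a)_{a\in I}$ which depends on the row only through $j_I$. For fixed $\kappa$, $j_I$, $l''\in\N^k$ and $s'\in\N^I$, consider the vector whose entry in the column $(l,\mu)$ is $\binom\mu\kappa[t^{s'}]\Phi$ if $l'=l''$, and $0$ otherwise. The rows of \eqref{eq:level} lie in the span of these vectors, with $|s'|\leq H/m$ and $|l''|\leq H/w_0$.

If $r_v(y)>0$, then $\Phi$ is obtained by substituting $\omega$ into the entire function
$$
\exp\Big(\sum_{a\in I}l_a\omega_a\Big)\prod_i\Big(\sum_{a\in I}x_{i,a}(\omega_a-\Lambda(j_a^*))\Big)^{\mu_i-\kappa_i}=\sum_{s'}\Phi_{s'}\omega^{s'}\,,
$$
which depends on the row only through $j^*$. With the constant $C$ from the bound $\|\omega_a\|\leq CR$, we infer from \eqref{eq:errors} that $\sum|\Phi_{s'}|(eCR)^{|s'|}\leq e^{O(H/m)}$. Discarding the terms with $|s'|\geq QH$ thus changes \eqref{eq:level} by at most $e^{(-Q+O(1/m))H}$. After this change, the rows lie in the span of vectors defined as before, with $j^*$ in place of $j_I$, with $\Phi_{s'}$ in place of $[t^{s'}]\Phi$, and with $|s'|<QH$.

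In both cases, the rank is at most
$$
CR^{(n+1)(N-k)-r_v(y)}\cdot H^{N-k}\Big(\frac H{w_0}\Big)^k\cdot\frac{(\theta_v(y)H)^m}{m!\,w_1\cdots w_m}\,.
$$
By \eqref{eq:M}, the quotient of this number by $M$ is at most
$$
Cm^{2N}R^{-\phi_v(y)}\big(\theta_v(y)/\theta\big)^m\leq Cm^{2N}e^{-\sigma^2m}=O(1/m)\,.
$$

The matrix of $\Delta_v$ is therefore the sum of a matrix of rank $O(M/m)$ and of a matrix with entries bounded by $e^{(-\Gamma_v+O(1/m))H}$. The entries of the first one are then bounded by $e^{O(H/m)}$. Expand $\Delta_v$ by multilinearity in the rows. A nonzero term takes only $O(M/m)$ rows from the first matrix, so that
$$
|\Delta_v|_v\leq2^MM!\exp\big(MH(-\Gamma_v+O(1/m))\big)\,.
$$
Since $\log M=o(H)$ as $H\to\infty$, this proves \eqref{eq:local}.
\end{proof}

\section{Existence of suitable expansions}

We now show that the elements of $\bR$ admit, at every scale, an expansion of the same simple kind. To avoid repeated extractions of subsequences, we fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. A property holds for \emph{almost all} $w$ if it holds on a set of $\mathcal U$.

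A \emph{moving number} is a sequence $\zeta=(\zeta_w)_{w\geq1}$ of complex numbers, two sequences being identified if they agree for almost all $w$. Moving numbers form a field containing $\C$. We set
$$
\rho(\zeta):=-\lim_{\mathcal U}\frac{\log|\zeta_w|}{w}\in[-\infty,+\infty]\,.
$$
We have $\rho(\zeta+\zeta')\geq\min\{\rho(\zeta),\rho(\zeta')\}$, and $\rho(\zeta\zeta')=\rho(\zeta)+\rho(\zeta')$ whenever the sum makes sense. Nonzero constants satisfy $\rho=0$.

Given $K$ and $S$ as above, let $\mathcal K$ be the field of moving numbers whose terms lie in $K$ and have logarithmic height $O(w)$. On $\mathcal K$, we define $\rho_v$ in the same way as $\rho$, using $|\cdot|_v$. It is finite on $\mathcal K^*$. A \emph{monomial} is the product of a constant of $K^*$ and of an element of $\mathcal K$ whose terms are $S$-units. A \emph{thin series} $f$ is a finite or countable family $(z_j)$ of monomials such that
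$$
\sum_je^{-s\rho(z_j)}<\infty\qquad\text{for every }s>0\,.
$$
For real $\delta$, we let $f^{<\delta}$ denote the finite sum of the $z_j$ with $\rho(z_j)<\delta$.

We say that a moving number $\beta$ is \emph{expandable} if, for some $K$ and $S$, there are $Y_1,\ldots,Y_L\in\mathcal K^*$ and thin series $f_1,\ldots,f_L$ such that $\rho(\beta-\sum_iY_if_i^{<\delta})$ tends to $+\infty$ with $\delta$. We then write $\beta\approx\sum_iY_if_i$. By the ultrametric inequality, we have in this case
\begin{equation}\label{eq:tail}
\rho\Big(\beta-\sum_iY_if_i^{<\delta}\Big)\geq\delta+\min_i\rho(Y_i)\qquad\text{for all }\delta\,.
\end{equation}
The termwise products of two thin series $f$ and $g$ form a thin series $fg$. As $\rho$ is bounded below on each of them, $\rho(f^{<\delta}g^{<\delta}-(fg)^{<\delta})\geq\delta-O(1)$. Hence the expandable numbers form a ring. It contains $\Q$ and all the fields $\mathcal K$.

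\begin{prop}\label{prop:exp}
Every element of $\bR$ is expandable.
\end{prop}

\begin{proof}
It is enough to treat the generators of $\bR$.

\step{$M$-values.}
Consider an $M$-value $f(\alpha)$. The function $f$ is a coordinate of a vector of convergent series satisfying a system $\boldsymbol f(z)=A(z)\boldsymbol f(z^q)$, where $A$ is a matrix of rational functions. Let $K$ contain $\alpha$ and all the coefficients involved, and let $S$ be such that $\alpha$ is an $S$-unit. Choose $\alpha'=\alpha^{q^{k_0}}$ so small that the disk $|z|\leq|\alpha'|$ lies inside the disk of convergence of $\boldsymbol f$ and contains no nonzero pole of $A$.

Iterating the system expresses $f(z)$ as a $K(z)$-linear combination of the coordinates of $\boldsymbol f(z^{q^{k_0}})$. Taking Laurent expansions at $\alpha$, we see that $f(\alpha)$ is a $K$-linear combination of the coordinates of $\boldsymbol g(\alpha')$, where $\boldsymbol g$ collects the vectors $(z\,d/dz)^j\boldsymbol f$ for $j$ up to some bound. Differentiating the system gives $\boldsymbol g(z)=B(z)\boldsymbol g(z^q)$, where the poles of $B$ are poles of $A$.

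For $q^k\leq w<q^{k+1}$, set $z_w:=(\alpha')^{q^k}$. Then
$$
\boldsymbol g(\alpha')=B(\alpha')B\big((\alpha')^q\big)\cdots B\big((\alpha')^{q^{k-1}}\big)\,\boldsymbol g(z_w)\,.
$$
The entries of this product of matrices have height $O(1+q+\cdots+q^{k-1})=O(w)$. The moving number $z=(z_w)$ is a monomial with $\rho(z)>0$. The nonzero Taylor terms of each coordinate of $\boldsymbol g(z)$ form a thin series, and the remainder after degree $j$ is $O(|z_w|^{j+1})$. Hence $f(\alpha)$ is expandable.

\step{Numbers of linear complexity.}
We may assume that $\xi=\sum_{k\geq1}a_kb^{-k}$ is irrational, with $p(n)\leq Cn$ for all $n\geq 1$. We use the classical analysis of special blocks. Given $w$, choose $n\in[w,2w)$ with $p(n+1)-p(n)\leq2C$. Call a block of length $n$ \emph{special} if it occurs followed by two different digits. There are at most $2C$ special blocks. Call a position $k\geq0$ special if $U_k:=a_{k+1}\cdots a_{k+n}$ is special. A block $U_k$ that is not special determines $U_{k+1}$. As the expansion is not eventually periodic, any $p(n)+1$ consecutive positions include a special one.

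Let $k_0$ be the first special position. Given $k_j$, with block $U$, define $k_{j+1}$ as follows.
\begin{itemize}
\item[(1)] If $U$ occurs again at a position in $(k_j,k_j+n/2]$, let $k_{j+1}$ be the last such position.
\item[(2)] Otherwise, let $k_{j+1}$ be the next special position.
\end{itemize}
An interval of length $n/2$ contains at most two of the $k_j$ with a given block, hence at most $4C$ in all. Thus there is a constant $C'$, independent of $w$, such that
\begin{equation}\label{eq:positions}
j/C'-1\leq k_j/w\leq C'(j+1)\,.
\end{equation}

In Case (1), the block $U$ has period $k_{j+1}-k_j\leq n/2$. By the theorem of Fine and Wilf, this is a multiple of its least period. So $a_{k_j+1}\cdots a_{k_{j+1}}$ is a power of a word $V$ that depends only on $U$. These digits contribute $(b^{-k_j}-b^{-k_{j+1}})Y$ to $\xi$, where $Y$ is the rational number $0.VVV\cdots$. In Case (2), the word $V=a_{k_j+1}\cdots a_{k_{j+1}}$ is determined by $U$ and the digit that follows it. It contributes $b^{-k_j}Y$, where $Y=0.V$.

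Together with $0.a_1\cdots a_{k_0}$, the rational numbers $Y$ form a list whose length is bounded independently of $w$, and they have height $O(w)$. For fixed $j$, the case that occurs and the place of $Y$ in the list are the same for almost all $w$. By \eqref{eq:positions}, the moving numbers $\pm b^{-k_j}$ are monomials, for a suitable $S$, and they form thin series. The digits beyond $k_j$ contribute at most $b^{-k_j}$. Hence $\xi$ is expandable.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:measure}}

Both theorems follow from the next statement.

\begin{prop}\label{prop:vanishing}
Let $\lambda_1,\ldots,\lambda_r$ be as in Theorem~\ref{thm:main}, and let $\beta_0,\ldots,\beta_r$ be expandable moving numbers. If $\rho(\beta_0+\beta_1\lambda_1+\cdots+\beta_r\lambda_r)=+\infty$, then $\rho(\beta_i)=+\infty$ for every $i$.
\end{prop}

\begin{proof}
The $\mathbb Q$-span of $\lambda_1,\ldots,\lambda_r$ and $2\pi\sqrt{-1}$ has a basis $\ell_1,\ldots,\ell_{n+1}$, with $\ell_{n+1}=2\pi\sqrt{-1}$ and the other $\ell_k$ among the $\lambda_i$. The numbers $\alpha_k:=e^{\ell_k}$, $1\leq k\leq n$, are multiplicatively independent. After an injective rational linear change of the coefficients, we may assume that
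\begin{equation}\label{eq:relation}
\rho(\beta_0\ell_0+\cdots+\beta_{n+1}\ell_{n+1})=+\infty\,,
\end{equation}
with the notation of Section~\ref{sec:ineq}. It is enough to show that $\rho(\beta_k)=+\infty$ for $k\leq n$, since the case $k=n+1$ then follows from \eqref{eq:relation}. Choose $K$ and $S$ such that $2$ and the $\alpha_k$ are $S$-units, and such that $\beta_k\approx\sum_{i=1}^LY_if_{k,i}$ for all $k$, with the same $Y_1,\ldots,Y_L\in\mathcal K^*$.

\step{Step 1: normalization.}
We use the $S$-unit theorem \cite{Ev84,vdPS}: for fixed $c_1,\ldots,c_h\in K^*$, the equation $c_1z_1+\cdots+c_hz_h=0$ has, up to a common factor, only finitely many solutions in $S$-units with no vanishing proper subsum. Applied to a minimal linear relation, it shows that monomials which are pairwise nonproportional over $K$ are linearly independent over $K$. Hence the $K$-span $\mathbb A$ of the monomials is graded by $\rho$. It is a domain, being a subring of $\mathcal K$. Collecting its terms of each degree, a thin series has well-defined homogeneous components in $\mathbb A$.

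Multiplying all the $\beta_k$ by an element of $\mathcal K^*$ changes neither the hypothesis nor the conclusion. Choose a maximal subfamily of the $Y_i$ that is linearly independent over $\mathbb A$, and express the others in terms of it after multiplication by a nonzero element of $\mathbb A$. Then multiply by a common denominator of the $Y_i$, and by a large power of the monomial $(2^{-w})_w$. In this way we may assume that:
\begin{itemize}
\item the $Y_i$ are linearly independent over $\mathbb A$;
\item their terms are algebraic integers;
\item every monomial occurring in the $f_{k,i}$ satisfies $\rho>0$.
\end{itemize}

Let $\mathcal M$ be the monoid generated by these monomials $z_j$ modulo $K^*$. We represent each element of $\mathcal M$ by a monomial whose terms are $S$-units. Set $\mathcal N(\delta):=\#\{z\in\mathcal M:\rho(z)<\delta\}$. For every $s>0$, thinness gives
$$
\sum_{z\in\mathcal M}e^{-s\rho(z)}\leq\prod_j\big(1-e^{-s\rho(z_j)}\big)^{-1}<\infty\,.
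$$
Therefore $\mathcal N(\delta)$ is finite, it is at least $1$ for $\delta>0$, and
\begin{equation}\label{eq:subexp}
\log\mathcal N(\delta)=o(\delta)\qquad(\delta\to\infty)\,.
\end{equation}

If all the homogeneous components of the $f_{k,i}$ with $k\leq n$ vanish, then \eqref{eq:tail} ends the proof. Assume by contradiction that some $f_{k_1,i_1}$, with $k_1\leq n$, has a nonzero component, and let $y_1$ be the least degree of such a component. Fix an integer $C$ exceeding $y_1$ and all $|\rho_v(Y_i)|$, $v\in S$. The constants $C$, $C_1$ and $C_2$ do not depend on the positive integer $\delta$ introduced next.

\step{Step 2: the coordinates.}
Let $x_1,\ldots,x_N$ be the moving numbers $\varepsilon Y_iz$, where $\varepsilon$ runs over a fixed integral basis of $K$, $1\leq i\leq L$, and $z\in\mathcal M$ satisfies $\rho(z)<\delta$. Thus $N=[K:\mathbb Q]\,L\,\mathcal N(\delta)$. The $x_a$ are linearly independent over $\mathbb Q$, and their terms are $S$-integers.

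Set $c_{a,v}:=\lceil\rho_v(x_a)\rceil-1$. Then Condition (i) of Proposition~\ref{prop:ineq} holds for almost all $w$, and so does Condition (iii) for each given $T$. By the product formula, $\sum_{v\in S}n_v\rho_v(z)=0$ for $z\in\mathcal M$. Hence, for every $a$,
\begin{equation}\label{eq:unitcost}
-\sum_{v\in S}n_vc_{a,v}\leq C_1:=(C+1)\sum_{v\in S}n_v\,.
\end{equation}

\step{Step 3: the small linear forms.}
For $z\in\mathcal M$ with $\rho(z)<\delta$, and $0\leq k\leq n+1$, we can write
$$
\sum_iY_i(zf_{k,i})^{<\delta}=\sum_ag_{a,k}(z)x_a\,,\qquad g_{a,k}(z)\in\mathbb Q\,.
$$
By \eqref{eq:tail}, the difference between this number and $z\beta_k$ satisfies $\rho\geq\delta-C$. We infer from \eqref{eq:relation} that
$$
\rho\Big(\sum_{a,k}g_{a,k}(z)\ell_kx_a\Big)\geq\delta-C\,.
$$
Let $\mathcal G$ be the set of the vectors $g(z)$, multiplied by a common denominator, and set $y_0:=\delta-C-1$. Then Condition (ii) holds for almost all $w$. So Proposition~\ref{prop:ineq} applies.

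We claim that $\rk(y)\geq\mathcal N(y-2C)$ for every integer $y\leq y_0$. Let $u=\sum m_zz$ be a nontrivial rational combination of the $z\in\mathcal M$ with $\rho(z)<y-2C$. Let $y_2<y-2C$ be the least degree of a nonzero component of $u$. Since $\mathbb A$ is a domain, $uf_{k_1,i_1}$ has a nonzero component of degree $y_1+y_2<y-C<\delta$. Hence $\sum m_zg_{a,k_1}(z)\neq0$ for some $x_a=\varepsilon Y_{i_1}z'$ with $\rho(z')=y_1+y_2$. For this index $a$,
$$
c_{a,v_0}<\rho(x_a)\leq y_1+y_2+C<y\,.
$$
The projections of these vectors $g(z)$ are thus linearly independent, which proves the claim.

\step{Step 4: conclusion.}
By Proposition~\ref{prop:ineq} and \eqref{eq:unitcost}, every positive integer $\delta$ satisfies
$$
\sum_{y\leq\delta-3C-1}\mathcal N(y)\leq C_2\,\mathcal N(\delta)\,,\qquad C_2:=(n+2)C_1[K:\mathbb Q]L\,.
$$
Keeping only the last $2C_2$ terms of the sum, we obtain
$$
\mathcal N(\delta)\geq2\,\mathcal N(\delta-3C-2C_2)\,.
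$$
So $\mathcal N$ grows at least exponentially, contrary to \eqref{eq:subexp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider a linear relation between $1,\lambda_1,\ldots,\lambda_r$ with coefficients $\beta_i\in\bF$. After clearing denominators, the $\beta_i$ belong to $\bR$, so they are expandable by Proposition~\ref{prop:exp}. Proposition~\ref{prop:vanishing} gives $\rho(\beta_i)=+\infty$ for every $i$. As the $\beta_i$ are constants, they are all zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Assume that no constant $C$ is suitable. For every $j\geq1$, there are then $H_j\geq2$ and coefficients $\beta_i^{(j)}$ as in the statement for which the linear form has absolute value less than $H_j^{-j}$. These forms are nonzero by Theorem~\ref{thm:main}, and only finitely many forms correspond to bounded $H$. Hence $H_j\to\infty$.

Passing to a subsequence, we may assume that the integers $\lceil\log H_j\rceil$ are distinct. Choose $\mathcal U$ so as to contain the set of these integers. The $\beta_i^{(j)}$, indexed by $w=\lceil\log H_j\rceil$, define moving numbers $\beta_i$. They are combinations of $\xi_1,\ldots,\xi_d$ with moving integer coefficients of height $O(w)$, so they are expandable by Proposition~\ref{prop:exp}. We have $\rho(\beta_0+\sum_i\beta_i\lambda_i)=+\infty$, while $\min_i\rho(\beta_i)\leq1$. This contradicts Proposition~\ref{prop:vanishing}.
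\end{proof}

\end{document}
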